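\documentclass[12pt]{article}

\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[a4paper, hmargin=2.75cm, vmargin={3.5cm, 3.5cm}]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\ep}{\varepsilon}
\newcommand{\card}{\operatorname{card}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\N}{\mathsf N}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fn}{\mathfrak n}
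\newcommand{\dd}{{\rm d}}
\newcommand{\ii}{{\rm i}}

\begin{document}

\title{Zeros of Hecke eigenforms on compact Shimura curves
and a uniqueness theorem for Hecke operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that the zeros of holomorphic Hecke eigenforms on a compact Shimura curve
become equidistributed as the weight grows. On the modular curve this follows from
mass equidistribution, which in the compact case is still a conjecture. We use instead
the absence of gaps in the mass: a Hecke eigenfunction keeps a fixed part of its
$L^s$-norm, $1\le s\le\infty$, on any given open set. The proof needs neither Fourier
expansions nor bounds for central $L$-values. It also applies to approximate eigenforms,
among which are certain linear combinations of almost as many eigenforms as the
dimension allows.
\end{abstract}

\section{Introduction and the main results}

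Let $B$ be a quaternion division algebra over a totally real field $K$, split at exactly
one real place. The results are new already for $K=\bQ$, and the reader may keep this
case in mind. We fix a maximal order $\cO\subset B$ and a non-zero ideal $\fn$ in the
ring of integers $R$ of $K$, and put
\[
\Gamma=\Gamma(\fn)=\{\gamma\in\cO\colon \nrd\gamma=1,\ \gamma\equiv1 \bmod \fn\cO\},
\]
where $\nrd$ is the reduced norm. The split place makes $\Gamma$ a cocompact lattice in
$G=\SL_2(\bR)$, and the quotient $\Gamma\backslash\bH$ of the upper half-plane is a
compact Shimura curve. We give $X=\Gamma\backslash G$ its invariant probability measure.

A holomorphic form $f$ of weight $k$ for $\Gamma$ will be identified with the function
\[
g=\begin{pmatrix}a&b\\c&d\end{pmatrix}\longmapsto (c\,\ii+d)^{-k}f(g\ii)
\]
on $X$, whose modulus is $y^{k/2}|f(z)|$, $z=x+\ii y=g\ii$. The space of these forms is
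denoted by $S_k$. We consider sequences $f_k\in S_k$ with $\|f_k\|_{L^2(X)}=1$, where
$k$ runs through an infinite set of weights, and ask where their zeros lie.

\begin{definition}
The sequence $(f_k)$ has regular growth if
\begin{equation}\label{eq:growth}
\frac1k\,\log\bigl(y^k|f_k(z)|^2\bigr)\underset{k\to\infty}\longrightarrow0
\qquad {\rm in\ }L^1_{\rm loc}(\bH).
\end{equation}
\end{definition}

The distributional Laplacian of the left-hand side is $4\pi/k$ times the counting measure
of the zeros of $f_k$, minus $y^{-2}\,\dd x\,\dd y$. Hence regular growth implies that
the zeros, counted with multiplicities, are equidistributed:
\begin{equation}\label{eq:zeros}
\card\{z\in D\colon f_k(z)=0\}=\frac{k}{4\pi}\iint_D\frac{\dd x\,\dd y}{y^2}+o(k)
\end{equation}
for every relatively compact $D\subset\bH$ whose boundary has zero area. The powers of a
fixed form show that some hypothesis is needed, and the natural one is that the $f_k$
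are Hecke eigenforms.

The usual road to~\eqref{eq:zeros} goes through equidistribution of the mass
$y^k|f_k|^2\,y^{-2}\dd x\,\dd y$. It was found by Nonnenmacher--Voros~\cite{NV} and
Shiffman--Zelditch~\cite{SZ}, and adapted to modular forms by Rudnick~\cite{Rudnick}.
It gives equidistribution of zeros in the following cases:

\medskip\noindent
(a) Hecke cusp forms on the non-compact modular curve (Holowinsky and
Soundararajan~\cite{HS}), with a rate (Lester, Matom\"aki and Radziwi{\l}{\l}~\cite{LMR}),
and linear combinations of up to a small power of $\log k$ such forms
(Huang~\cite{Huang});

\medskip\noindent
(b) Hilbert modular eigenforms, again on non-compact quotients
(Marshall~\cite{Marshall});

\medskip\noindent
(c) dihedral forms (Sarnak~\cite{Sarnak});

\medskip\noindent
(d) eigenforms on compact Shimura curves over $\bQ$ whose Hecke eigenvalues are not
abnormally small on average (Soundararajan~\cite{Sound}, see~\cite[Section~1.3]{Nelson});

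\medskip\noindent
(e) all eigenforms on these curves, assuming either a subconvex bound for triple product
$L$-functions (Watson~\cite{Watson}) or a conjectural bound for sums of Hecke eigenvalues
along quadratic polynomials (Nelson~\cite{Nelson}).

\medskip
The proofs of (a) and (b) depend on the Fourier expansion at a cusp. On compact curves,
mass equidistribution is an open problem~\cite[Conjecture~1.1]{Nelson}, and, to our
knowledge, so was~\eqref{eq:zeros}. Here we prove~\eqref{eq:zeros} unconditionally. We
do not prove mass equidistribution.

Our starting point is the idea behind the theorem of Benatar, Borichev and
Sodin~\cite{BBS} on the series $\sum\xi(n)z^n/n!$, which in turn develops~\cite{BNS}.
There, one does not have to identify the spectral measure of $\xi$. If its support has no
gaps, then local averages of the squared modulus are bounded from below, and
subharmonicity does the rest. For modular forms, the limits of the mass play the part of
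the spectral measure. That a weak local lower bound would suffice in this setting was
pointed out in~\cite[Section~1.1]{LMR}, whose authors remark that they could not make use
of it. We will show that the Hecke relations by themselves rule out gaps.

To define these relations, consider the prime ideals of $R$ at which $B$ is split and
which have a totally positive generator $p\equiv1\bmod\fn$. Choose one such generator for
each of them, and let $\cP$ be the resulting set. We write $\N a=\card(R/aR)$. The word
{\em squarefree} will always mean a product of distinct elements of $\cP$, the empty
product included, and a divisor of such a product is a subproduct. For squarefree $e$, set
\[
\cO(e)=\{\gamma\in\cO\colon \nrd\gamma=e,\ \gamma\equiv1\bmod\fn\cO\}.
\]
An element $\gamma\in\cO(e)$ acts on $G$ and on $\bH$ as the matrix
$\gamma/\sqrt{\det\gamma}$. The Hecke operator
\[
T_p\phi(g)=\sum_{\alpha\in\Gamma\backslash\cO(p)}\phi(\alpha g),\qquad p\in\cP,
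\]
is a sum of $\N p+1$ terms and makes sense for any function $\phi$ on $X$. These operators
commute, preserve $S_k$, are self-adjoint on $L^2(X)$, and have norm $\N p+1$ on each
$L^s(X)$. For $K=\bQ$ they are, up to normalization, the usual Hecke operators at the
unramified primes $p\equiv1\bmod\fn$.

\begin{definition}
We call $(f_k)$ a Hecke sequence if there are numbers $\lambda_{k,p}$ such that, for each
fixed $p\in\cP$,
\[
\lim_{k\to\infty}\|T_pf_k-\lambda_{k,p}f_k\|_{L^2(X)}=0.
\]
\end{definition}

Any sequence of normalized Hecke eigenforms of a fixed level is a Hecke sequence for a
suitable $\fn$.

\begin{theorem}\label{t1}
Every Hecke sequence has regular growth. In particular, the zeros of Hecke eigenforms of
weight $k\to\infty$ on a compact Shimura curve satisfy~\eqref{eq:zeros}.
\end{theorem}

The absence of gaps is a statement in which holomorphy plays no role. For
$U\subset\Gamma\backslash\bH$, let $\widetilde U$ be its preimage in $X$ under
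$\Gamma g\mapsto\Gamma g\ii$.

\begin{theorem}\label{t2}
Let $U\subset\Gamma\backslash\bH$ be open and non-empty. There are a finite set
$S\subset\cP$ and a constant $C$ such that
\begin{equation}\label{eq:control}
\|\phi\|_{L^s(X)}\le C\Bigl(\|\phi\|_{L^s(\widetilde U)}
+\sum_{p\in S}\|T_p\phi-\lambda_p\phi\|_{L^s(X)}\Bigr)
\end{equation}
for all $1\le s\le\infty$, all $\phi\in L^s(X)$, and all complex numbers $\lambda_p$.
\end{theorem}

For $s=2$, this has the shape of the estimate of Dyatlov and Jin~\cite{DJ}, with finitely
many Hecke operators in place of the Laplacian. Their theorem, like that of
Lindenstrauss~\cite{Lin}, relies on invariance of the limit measures under the geodesic
flow, which is not available for holomorphic forms. Our constant comes from a compactness
argument, so we get no rate in Theorem~\ref{t1}.

\medskip
Both theorems are proved in Section~\ref{sect:proof}. The main step is a uniqueness
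statement, Lemma~\ref{lem:unique}: a joint eigenfunction of the $T_p$ which vanishes on
$\widetilde U$ vanishes everywhere, even if it is not measurable. To prove it, we count in
two ways the solutions of the Hecke relations on a finite piece of a Hecke orbit which
vanish over a given open set. Let the piece be built from primes of norm at most $P$, and
measure dimensions relative to the size of its outermost Hecke sphere. On the one hand,
the spectral gap forces each new prime to lower the relative dimension, and since
$\sum1/\N p$ diverges, it ends up below $P^{-2}$. On the other hand, the right translates
of a single eigenfunction with a gap give one independent solution for each value taken
by the distance to its support. A Diophantine estimate shows that these values seldom
coincide, and the relative dimension is at least of order $P^{-1}$.

Several ingredients have earlier models. The use of a spectral gap on endomorphisms to
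expand subspaces comes from the dimension expanders of Lubotzky and Zelmanov~\cite{LZ},
and the inequality we get is an analogue of Tanner's bound~\cite{Tanner}. The divergence
of $\sum 1/\N p$ enters much as it does in Tao's entropy decrement~\cite{Tao}. The
filtration in Lemma~\ref{lem:filter} parallels the computation of the rank of Kubert's
universal distribution~\cite{Kubert}. Counting Hecke returns by integrality is familiar
from Bourgain and Lindenstrauss~\cite{BL}.

Section~\ref{sect:examples} contains three applications of the theorems.

\section{Proof of Theorems~\ref{t1} and~\ref{t2}}\label{sect:proof}

Implied constants may depend on $B$, $\cO$, $\fn$ and on the fixed subsets of $\bH$ under
discussion. They never depend on the weight or on the primes involved.

\subsection{Two lemmas on Hecke correspondences}

Both lemmas are standard. For $p\in\cP$, fix an isomorphism $\cO/p\cO\simeq M_2(R/p)$.
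For squarefree $e$, put
\[
\Sigma_e=\prod_{p\mid e}\mathbb P^1(R/p),\qquad
\sigma(e)=\card\Sigma_e=\prod_{p\mid e}(\N p+1).
\]
An element $\gamma\in\cO(e)$ has rank one modulo each $p\mid e$. Its kernels and its
images modulo these primes define two points $\ker\gamma$ and $\im\gamma$ of $\Sigma_e$.

\begin{lemma}\label{lem:cosets}
The reduction map $\Gamma\to\SL_2(R/e)$ is onto. The maps
$\ker\colon\Gamma\backslash\cO(e)\to\Sigma_e$ and $\im\colon\cO(e)/\Gamma\to\Sigma_e$ are
bijections. If $p\nmid e$, $\gamma\in\cO(e)$ and $\alpha\in\cO(p)$, then, in
$\Sigma_{ep}=\Sigma_e\times\Sigma_p$,
\begin{equation}\label{eq:kernels}
\ker(\alpha\gamma)=(\ker\gamma,\ \gamma^{-1}\ker\alpha),\qquad
\ker(\gamma\alpha)=(\alpha^{-1}\ker\gamma,\ \ker\alpha).
\end{equation}
\end{lemma}

\begin{proof}
The first claim is strong approximation for the group $B^1$ of elements of norm
one~\cite[Chapter~28]{Voight}. The conditions defining $\cO(e)$ are solvable at every
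finite place, and $e$, being totally positive, is a reduced
norm~\cite[Section~14.7]{Voight}. So strong approximation also shows that $\cO(e)$ is not
empty. Since $\Gamma$ is transitive on $\Sigma_e$, the map $\ker$ is onto.

Let the bar denote quaternion conjugation, so that $\im\bar\gamma=\ker\gamma$. If
$\ker\gamma=\ker\gamma'$, then $\gamma'\bar\gamma\in e\cO$, and therefore
$\gamma'\gamma^{-1}=\gamma'\bar\gamma/e\in\Gamma$. Thus $\ker$ is a bijection, and by
conjugation so is $\im$. Formulas~\eqref{eq:kernels} hold because $\alpha$ is invertible
modulo $e$ and $\gamma$ is invertible modulo $p$.
\end{proof}

Let $p\nmid e$ and $q=\N p$. All elements of $\cO(p)$ have the same determinant modulo
$e$. By Lemma~\ref{lem:cosets}, we can therefore choose representatives
$\alpha_0,\dots,\alpha_q$ of $\Gamma\backslash\cO(p)$ with
\begin{equation}\label{eq:reps}
\alpha_0\equiv\alpha_1\equiv\dots\equiv\alpha_q \bmod e\cO .
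\end{equation}
Then $Tu(g)=\sum_ju(\alpha_jg)$ is the Hecke operator of the double coset
$\Gamma(e\fn)\alpha_0\Gamma(e\fn)$. It acts on functions on $\Gamma(e\fn)\backslash G$ and
multiplies their mean values by $q+1$.

\begin{lemma}[Jacquet--Langlands, Gelbart--Jacquet]\label{lem:gap}
If $u\in L^2(\Gamma(e\fn)\backslash G)$ has zero mean, then
$\|Tu\|_2\le2q^{3/4}\|u\|_2$.
\end{lemma}

This is the classical form of the bound towards the Ramanujan conjecture. Indeed,
$\Gamma(e\fn)\backslash G$ is a fibre of the reduced norm on the adelic quotient of
$B^\times$ of level $e\fn$, and $T$ is induced by the adelic Hecke operator at $p$ composed
with a translation at the primes dividing $e$. Functions with zero mean on the fibres are
orthogonal to the one-dimensional automorphic representations. All other automorphic
representations correspond to cuspidal representations of ${\rm GL}_2$ over
$K$~\cite{JL}, and for those the eigenvalue at $p$ is at most $q^{1/2}(q^{1/4}+q^{-1/4})$
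in modulus~\cite{GJ} (see~\cite{BB} for a better exponent). What matters to us is that the
bound does not depend on $e$.

\subsection{A lemma on subharmonic functions}

The next lemma is the counterpart of~\cite[Lemma~3]{BBS} and~\cite[Lemma~3.2.1]{BNS};
compare also~\cite[Theorem~2.1]{LMR}.

\begin{lemma}\label{lem:sub}
Let $f_k\in S_k$, $\|f_k\|_{L^2(X)}=1$. Suppose that for every disc $D\subset\bH$,
\[
\liminf_{k\to\infty}\ \sup_D\, y^k|f_k(z)|^2>0 .
\]
Then $(f_k)$ has regular growth.
\end{lemma}

\begin{proof}
Let $u_k$ be the left-hand side of~\eqref{eq:growth}. The mean value inequality for
$|f_k|^2$ on discs of radius $1/k$ gives $y^k|f_k|^2\lesssim k^2$ on compact sets, and
then everywhere, by invariance. So $u_k\le o(1)$ uniformly.

Cover a given compact subset of $\bH$ by $O(r^{-2})$ Euclidean discs of a small radius
$r$. Each of them, say $D$, contains a point $z_k$ with $u_k(z_k)\ge-o(1)$. The function
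$u_k-\log y$ is subharmonic and $\log y$ is smooth. Hence the mean of $u_k$ over the disc
$\{|z-z_k|<2r\}\supset D$ is at least $-O(r^2)-o(1)$. Together with the upper bound, this
gives $\iint_D|u_k|\,\dd x\,\dd y\le O(r^4)+o(1)$. Now sum over the discs, let
$k\to\infty$, and then let $r\to0$.
\end{proof}

\subsection{An upper bound for the number of solutions with a gap}\label{sect:upper}

Fix complex numbers $\lambda_p$, $p\in\cP$, and a closed $\Gamma$-invariant set
$A\subsetneq\bH$. For squarefree $Q$ and $g\in G$, let $W_Q(g)$ be the space of left
$\Gamma$-invariant functions $\psi$ on $\bigcup_{e\mid Q}\cO(e)$ such that
\begin{equation}\label{eq:relations}
\sum_{\alpha\in\Gamma\backslash\cO(p)}\psi(\alpha\gamma)=\lambda_p\psi(\gamma)
\qquad\text{whenever }\gamma\in\cO(e)\text{ and } ep\mid Q,
\end{equation}
and $\psi(\gamma)=0$ whenever $\gamma g\ii\notin A$.

We first get rid of the eigenvalues. Let $\St_e$ be the space of functions on $\Sigma_e$
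whose sum over any one coordinate, the others being fixed, is zero; in particular,
$\St_1=\bC$. Then $\St_e=\bigotimes_{p\mid e}\St_p$ and $\dim\St_e=\N e$. Put
\[
V_e(g)=\bigl\{\psi\in\St_e\colon \psi(\ker\gamma)=0
\text{ for all }\gamma\in\cO(e)\text{ with }\gamma g\ii\notin A\bigr\}.
\]

\begin{lemma}\label{lem:filter}
We have $\dim W_Q(g)\le\sum_{e\mid Q}\dim V_e(g)$.
\end{lemma}

\begin{proof}
List the divisors $e_1=1,e_2,\dots$ of $Q$ so that the number of factors does not
decrease. Let $W^j$ consist of those $\psi\in W_Q(g)$ that vanish on $\cO(e_l)$ for all
$l<j$. Take $\psi\in W^j$, and view its restriction to $\cO(e_j)$ as a function on
$\Sigma_{e_j}$. By the first formula in~\eqref{eq:kernels}, its sums over the coordinate
$p\mid e_j$ are the left-hand sides of~\eqref{eq:relations} with $\gamma\in\cO(e_j/p)$.
These vanish. Thus restriction maps $W^j$ into $V_{e_j}(g)$, and its kernel is $W^{j+1}$.
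\end{proof}

Let $\pi$ be the natural unitary representation of $\SL_2(R/e)$ on $\St_e$. Each $\St_p$
is irreducible, because $\SL_2(R/p)$ is doubly transitive on the projective line. So $\pi$
is irreducible. Since $\ker(\gamma\gamma_0^{-1})=\gamma_0\ker\gamma$, we have
\begin{equation}\label{eq:equiv}
V_e(\gamma_0g)=\pi(\gamma_0)V_e(g),\qquad\gamma_0\in\Gamma .
\end{equation}
The map $g\mapsto V_e(g)$ is measurable and takes finitely many values. Set
\[
c_e=\frac1{\N e}\int_X\dim V_e(g)\,\dd g\in[0,1].
\]
Note that $\tau=1-c_1$ is the measure of the set $\{\Gamma g\colon g\ii\notin A\}$, so
$\tau>0$. The next lemma shows what happens when one prime is added.

\begin{lemma}\label{lem:step}
Let $p\nmid e$, $q=\N p\ge64$, and $\beta=4/\sqrt q$. Then
\[
c_{ep}\le c_e\Bigl(1-\frac{1-c_e}{2q\,(c_e+\beta)}\Bigr).
\]
\end{lemma}

\begin{proof}
Write $c=c_e$ and $n=\N e$, and take representatives $\alpha_j$ as in~\eqref{eq:reps}.
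Cut a function $\psi$ on $\Sigma_{ep}$ into the slices
\[
\psi_j(\ell)=\psi(\alpha_0^{-1}\ell,\ \ker\alpha_j),\qquad \ell\in\Sigma_e,\quad 0\le j\le q .
\]
By~\eqref{eq:kernels} and~\eqref{eq:reps}, $\psi_j(\ker\gamma)=\psi(\ker(\gamma\alpha_j))$
for $\gamma\in\cO(e)$. Hence $\psi\in V_{ep}(g)$ if and only if $\psi_j\in V_e(\alpha_jg)$
for all $j$ and $\sum_j\psi_j=0$. It follows that
\[
\dim V_{ep}(g)=\sum_j\dim V_e(\alpha_jg)-\dim\sum_jV_e(\alpha_jg).
\]
Let $\Pi(g)$ be the orthogonal projection of $\St_e$ onto $V_e(g)$, and let
\[
M(g)=\frac1{q+1}\sum_j\Pi(\alpha_jg).
\]
This is a non-negative operator whose range is $\sum_jV_e(\alpha_jg)$. So the last
identity reads
\begin{equation}\label{eq:dim}
\dim V_{ep}(g)=(q+1)\tr M(g)-\rank M(g).
\end{equation}

By~\eqref{eq:equiv}, $\Pi$ is a function on $\Gamma(e\fn)\backslash G$. In the rest of the
proof, integrals are taken over this space with its probability measure. The group
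$\Gamma$ normalizes $\Gamma(e\fn)$ and acts on the quotient by measure-preserving left
translations. Hence $\int\Pi$ commutes with $\pi(\Gamma)$. By Lemma~\ref{lem:cosets} and
Schur's lemma it is a scalar, and taking traces we get $\int\Pi=cI$. Then also
$\int M=cI$.

Apply Lemma~\ref{lem:gap} to each matrix entry of $\Pi-cI$. In the Hilbert--Schmidt norm,
this gives
\[
\int\|M-cI\|^2\le\beta\int\|\Pi-cI\|^2=\beta\,nc(1-c).
\]
Thus $\int\tr M=nc$ and $\int\tr M^2\le nc\,(c+\beta(1-c))$. Since
$(\tr M)^2\le\rank M\cdot\tr M^2$ at every point, the Cauchy--Schwarz inequality yields
\[
\int\rank M\ge\frac{nc}{c+\beta(1-c)}\,,
\]
which is trivially true for $c=0$ as well. Integrating~\eqref{eq:dim} and dividing by $n$,
we obtain
\[
q\,c_{ep}\le(q+1)c-\frac{c}{c+\beta(1-c)}=qc-\frac{c(1-c)(1-\beta)}{c+\beta(1-c)}\,.
\]
It remains to note that $\beta\le\frac12$.
\end{proof}

From now on, $P$ is a large parameter, and
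\begin{equation}\label{eq:Q}
Y=(\log P)^4,\qquad Q=\prod_{p\in\cP,\ Y<\N p\le P}p,\qquad H=\sum_{p\mid Q}\frac1{\N p}\,.
\end{equation}
Up to finitely many exceptions, $\cP$ represents all the prime ideals in the principal
narrow ray class modulo $\fn$. By the prime ideal theorem for ray classes,
\begin{equation}\label{eq:primes}
H\simeq\log\log P,\qquad\log\N Q\lesssim P .
\end{equation}

\begin{lemma}\label{lem:upper}
For all large $P$,
\[
\int_X\ \sum_{e\mid Q}\dim V_e(g)\,\dd g=\sum_{e\mid Q}c_e\,\N e\le\frac{\sigma(Q)}{P^2}\,.
\]
\end{lemma}

\begin{proof}
Suppose first that $Q/e$ has at most $Y$ factors. Then, for large $P$,
\[
\sum_{p\mid e}\frac1{\N p}\ge H-1\ge1+\frac4\tau\,.
\]
Build $e$ from $1$ by adding one prime at a time. By Lemma~\ref{lem:step}, the current
value $c$ never increases, so $1-c\ge\tau$ throughout. Consider the step that adds a prime
of norm $q$.

If $c\ge4/\sqrt q$, then $c$ drops by at least $\tau/(4q)$. The total drop is at most $1$,
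so the sum of $1/q$ over such steps is at most $4/\tau$.

If $c<4/\sqrt q$, then $c$ is multiplied by at most $1-\tau/(16\sqrt q)$. The sum of $1/q$
over these steps is at least $1$. Since $q>Y$, the sum of $1/\sqrt q$ over them is at least
$\sqrt Y$.

Therefore $c_e\le\exp(-\tau\sqrt Y/16)$. As $\sum_{e\mid Q}\N e=\sigma(Q)$, the divisors
considered so far contribute at most $\sigma(Q)\exp(-\tau(\log P)^2/16)$.

For the other divisors, $m=Q/e$ has more than $Y$ factors, and we only use $c_e\le1$. Their
contribution is at most
\[
\N Q\sum_m\frac1{\N m}\le\N Q\cdot2^{-Y}\prod_{p\mid Q}\Bigl(1+\frac2{\N p}\Bigr)
\le\sigma(Q)\,2^{-Y}\exp(2H).
\]
By~\eqref{eq:primes}, both contributions are $o(\sigma(Q)P^{-2})$.
\end{proof}

\subsection{The distance to a closed set}\label{sect:distance}

Let $Z\subsetneq\bH$ be closed, non-empty and $\Gamma$-invariant, and let
$\rho(z)=\dist(z,Z)$ be the hyperbolic distance to $Z$. We need a set of positive area on
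which $\rho$ has some second order regularity. Facts of this kind go back to
Federer~\cite{Federer}.

\begin{lemma}\label{lem:dist}
There are a number $r$ with $0<r<\sup\rho$ and a compact set $E\subset\{\rho<r\}$ of
positive area such that:

\smallskip\noindent
{\rm(i)} $\rho$ is differentiable at each $z\in E$, its hyperbolic gradient $\nu(z)$ is a
unit vector, and $\nu$ is Lipschitz on $E$;

\smallskip\noindent
{\rm(ii)} for $0<\ep\le1$, an $\ep$-separated subset of $E$ on which $\rho$ is constant
has $\lesssim1/\ep$ points.
\end{lemma}

\begin{proof}
Take a point where $\rho=2a>0$, and let $D$ be the closed hyperbolic disc of radius $a/2$
around it. Put $r=3a/2$. Let $E_0$ be the set of midpoints of the geodesic segments
$[b,w]$ with $b\in D$, $w\in Z$ and $\dist(b,w)=\rho(b)$. This set is compact. If $z$ is
such a midpoint, then
\[
\rho(b)-\dist(\zeta,b)\le\rho(\zeta)\le\dist(\zeta,w),\qquad\zeta\in\bH,
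\]
and at $\zeta=z$ both bounds equal $\rho(b)/2\in[3a/4,5a/4]$. In particular, $\rho(z)<r$.

The two bounds are smooth for $\dist(\zeta,z)\le a/2$, with uniformly bounded second
derivatives. They touch at $z$, so they have a common differential $L_z$ there. Hence
\begin{equation}\label{eq:taylor}
\rho(\zeta)=\rho(z)+L_z(\zeta-z)+O(|\zeta-z|^2),\qquad z\in E_0,\quad\dist(\zeta,z)\le a/2 .
\end{equation}
The gradient $\nu(z)$ is the unit vector pointing towards $b$.

Let $z,z'\in E_0$ be close to each other, and let $|h|=|z-z'|$. Computing
$\rho(z+h)-\rho(z)$ from the expansion at $z$ and from the expansion at $z'$, we find that
$L_zh-L_{z'}h=O(|h|^2)$. So $\|L_z-L_{z'}\|\lesssim|z-z'|$, and (i) holds on $E_0$. The
Lipschitz map $z\mapsto\exp_z(\rho(z)\nu(z))$ sends $E_0$ onto $D$. Therefore $E_0$ has
positive area.

Choose $z_0\in E_0$ such that every neighbourhood of $z_0$ meets $E_0$ in a set of positive
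area. Let $E$ be the intersection of $E_0$ with a small closed disc around $z_0$, and let
$L=L_{z_0}$. If the disc is small enough, then~\eqref{eq:taylor} shows that
$|L(z-z')|\le\frac12\|L\|\,|z-z'|$ whenever $z,z'\in E$ and $\rho(z)=\rho(z')$. For such
pairs, orthogonal projection onto the line $\ker L$ reduces the distance by a factor of at
most $2$. This gives (ii).
\end{proof}

\subsection{Counting coincidences}

We keep $\rho$ and $E$ as above. For $z\in E$, let
\[
\cT(z)=\{\delta\in B^1\colon\delta z\in E,\ \rho(\delta z)=\rho(z)\}.
\]

\begin{lemma}\label{lem:ties}
For almost every $z\in E$ and every $t\ge1$,
\[
\card\{\delta\in\cT(z)\colon d\delta\in\cO\text{ for some non-zero }d\in R
\text{ with }\N d\le t\}\lesssim t,
\]
with a constant independent of $z$.
\end{lemma}

\begin{proof}
Fix $\delta\in B^1$. The function $\rho\circ\delta-\rho$ vanishes on the compact set
$\{z\in E\colon\delta\in\cT(z)\}$ and is differentiable at its points. So its differential
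vanishes at the density points of this set. The group $B^1$ is countable and acts by
isometries. Hence, for almost every $z\in E$,
\[
\delta_*\nu(z)=\nu(\delta z)\qquad\text{for all }\delta\in\cT(z).
\]

Fix such a $z$. Let $\delta$ and $\delta'\ne\pm\delta$ be two of the elements being
counted, with denominators $d$ and $d'$. Then $\eta=\delta'\delta^{-1}$ takes
$\nu(\delta z)$ to $\nu(\delta'z)$. The group $\PSL_2(\bR)$ acts simply transitively on
unit tangent vectors, and $\nu$ is Lipschitz on the compact set $E$. Therefore, for one of
the two signs, the matrix $\eta\mp1\in M_2(\bR)$ satisfies
\[
\|\eta\mp1\|\lesssim|\delta z-\delta'z| .
\]
Consequently, $|\nrd(\eta\mp1)|\lesssim|\delta z-\delta'z|^2$ at the split real place. At
every other real place, $\eta$ is a Hamilton quaternion of norm one, and
$|\nrd(\eta\mp1)|\le4$.

On the other hand, $\delta^{-1}=\bar\delta$, so $dd'(\eta\mp1)$ is a non-zero element of
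$\cO$. As $B$ is a division algebra, its reduced norm is a non-zero element of $R$.
Multiplying over the real places, we get
\[
1\lesssim(\N d\,\N d')^2\,|\delta z-\delta'z|^2 .
\]
This bound alone would separate the points only by $t^{-2}$, but the denominator can be
improved. Since $\nrd\eta=1$, we have $\nrd(\eta\mp1)=2\mp(\eta+\bar\eta)$. Since
$dd'\eta\in\cO$, already $dd'\nrd(\eta\mp1)$ belongs to $R$, and it is not zero. Hence
\[
1\lesssim\N d\,\N d'\,|\delta z-\delta'z|^2\le t^2\,|\delta z-\delta'z|^2 .
\]
Thus the points $\delta z$, with $\delta$ taken up to sign, are at mutual distances
$\gtrsim1/t$. They lie in one level set of $\rho$ in $E$, and
Lemma~\ref{lem:dist}(ii) applies.
\end{proof}

With $Q$ as in~\eqref{eq:Q} and $g\in G$, put
\begin{align*}
I(g)&=\{\gamma\in\cO(Q)\colon\gamma g\ii\in E\},\\
J(g)&=\{(\gamma,\gamma')\in I(g)^2\colon\rho(\gamma g\ii)=\rho(\gamma'g\ii)\}.
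\end{align*}
These sets are finite, and their cardinalities depend only on $\Gamma g$.

\begin{lemma}\label{lem:moments}
We have
\[
\int_X\card I(g)\,\dd g\simeq\sigma(Q),\qquad
\int_X\card J(g)\,\dd g\lesssim P\,\sigma(Q).
\]
\end{lemma}

\begin{proof}
Let $E^*=\{g\in G\colon g\ii\in E\}$. This set has finite positive Haar measure $|E^*|$.
Split $\cO(Q)$ into its $\sigma(Q)$ cosets $\gamma\Gamma$, unfold the integral over $X$ to
an integral over $G$, and replace $\gamma g$ by $g$. This shows that the first integral
equals $\sigma(Q)|E^*|$. Writing $\delta=\gamma'\gamma^{-1}$, we find in the same way that
\[
\int_X\card J(g)\,\dd g=\int_{E^*}\ \sum_{\delta\in\cT(g\ii)}w(\delta)\,\dd g,
\qquad
w(\delta)=\card\{\gamma\in\cO(Q)/\Gamma\colon\delta\gamma\in\cO(Q)\}.
\]

Suppose that $w(\delta)\ne0$, say $\delta\gamma=\gamma'$. Then
$Q\delta=\gamma'\bar\gamma\in\cO$. Let $d=d(\delta)$ be the product of those $p\mid Q$ at
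which $\delta$ does not lie in the completion of $\cO$. Then $d\delta\in\cO$, and $d\delta$
is non-zero modulo each $p\mid d$. For these $p$, we have
$(d\delta)\gamma=d\gamma'\equiv0\bmod p$. So the image of $\gamma$ modulo $p$ is the kernel
of $d\delta$ modulo $p$, and is determined by $\delta$. By Lemma~\ref{lem:cosets},
\[
w(\delta)\le\frac{\sigma(Q)}{\sigma(d)}\le\frac{\sigma(Q)}{\N d}\,.
\]
By Lemma~\ref{lem:ties}, for almost every $g\in E^*$, the elements $\delta\in\cT(g\ii)$
with $2^j\le\N d(\delta)<2^{j+1}$ contribute $\lesssim\sigma(Q)$ to the sum.
By~\eqref{eq:primes}, only $\lesssim P$ values of $j$ occur.
\end{proof}

\subsection{Uniqueness}

\begin{lemma}\label{lem:unique}
Let $\phi\colon X\to\bC$ be any function such that $T_p\phi=\lambda_p\phi$ at every point,
for all $p\in\cP$. If $\phi$ vanishes on $\widetilde U$ for a non-empty open set
$U\subset\Gamma\backslash\bH$, then $\phi=0$.
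\end{lemma}

\begin{proof}
Suppose that $\phi\ne0$, and let $Z$ be the closure of $\{g\ii\colon\phi(g)\ne0\}$. This
is a non-empty, proper, closed, $\Gamma$-invariant subset of $\bH$. Take $\rho$, $r$ and
$E$ from Section~\ref{sect:distance}, and use Section~\ref{sect:upper} with the proper
closed set $A=\{\rho\le r\}$.

Fix $g\in G$. Let $t_1<\dots<t_m$ be the distinct values of $\rho(\gamma g\ii)$,
$\gamma\in I(g)$, say $t_j=\rho(\gamma_jg\ii)$. Put $t_{m+1}=r$, which exceeds them all.
We claim that
\begin{equation}\label{eq:lower}
\dim W_Q(g)\ge m .
\end{equation}
Since $\rho(\gamma_jg\ii)<t_{j+1}$, the definition of $Z$ provides $h_j\in G$ with
\[
\phi(\gamma_jgh_j)\ne0,\qquad
\dist(h_j\ii,\ii)=\dist(\gamma_jgh_j\ii,\gamma_jg\ii)<t_{j+1}.
\]
The function $\psi_j(\gamma)=\phi(\gamma gh_j)$ satisfies~\eqref{eq:relations}. If
$\psi_j(\gamma)\ne0$, then $\gamma gh_j\ii\in Z$, and so
$\rho(\gamma g\ii)\le\dist(h_j\ii,\ii)<t_{j+1}$. It follows that $\psi_j\in W_Q(g)$ and
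that $\psi_j(\gamma_l)=0$ for $l>j$. The matrix $(\psi_j(\gamma_l))$ is thus triangular
with non-zero diagonal, which proves~\eqref{eq:lower}.

By the Cauchy--Schwarz inequality, \eqref{eq:lower} and Lemma~\ref{lem:filter},
\[
(\card I(g))^2\le m\card J(g)\le\card J(g)\sum_{e\mid Q}\dim V_e(g).
\]
Take square roots, integrate over $X$, and use the Cauchy--Schwarz inequality again. Then
Lemmas~\ref{lem:upper} and~\ref{lem:moments} give
\[
\sigma(Q)^2\lesssim P\,\sigma(Q)\cdot\frac{\sigma(Q)}{P^2}\,,
\]
which is false for large $P$.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem~\ref{t2}]
First fix a sequence $\lambda=(\lambda_p)_{p\in\cP}$. Consider the vector space of
finitely supported measures on $X$; its algebraic dual is the space of all functions on
$X$. It contains the functionals
\[
\phi\mapsto\phi(u),\quad u\in\widetilde U,\qquad\text{and}\qquad
\phi\mapsto(T_p\phi-\lambda_p\phi)(w),\quad w\in X,\ p\in\cP .
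\]
By Lemma~\ref{lem:unique}, no non-zero function annihilates all of them, so they span the
whole space. Hence, for each $x\in X$, there is an identity with finitely many terms
\[
\phi(x)=\sum_la_l\,\phi(u_l)+\sum_jb_j\,(T_{p_j}\phi-\lambda_{p_j}\phi)(w_j),
\qquad u_l\in\widetilde U,
\]
which holds for {\em all} functions $\phi$.

The Hecke operators commute with right translations. So the identity remains true when
$x$, $u_l$, $w_j$ are replaced by $xh$, $u_lh$, $w_jh$, for any $h\in G$. Let $\Omega$ be
an open neighbourhood of the identity in $G$, so small that $u_l\Omega\subset\widetilde U$
for all $l$, and that $h\mapsto x'h$ is injective on $\Omega$ for every $x'\in X$. Taking
$L^s$-norms in $h\in\Omega$, we get
\[
\|\phi\|_{L^s(x\Omega)}\le\sum_l|a_l|\,\|\phi\|_{L^s(\widetilde U)}
+\sum_j|b_j|\,\|T_{p_j}\phi-\lambda_{p_j}\phi\|_{L^s(X)} .
\]
Finitely many sets $x\Omega$ cover $X$. This proves~\eqref{eq:control} for the given
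$\lambda$, with a finite set $S(\lambda)$ and a constant $C(\lambda)$ independent of $s$.

If $\sum_{p\in S(\lambda)}|\lambda'_p-\lambda_p|<1/(2C(\lambda))$, then, by the triangle
inequality, \eqref{eq:control} holds for $\lambda'$ with the same set and the constant
$2C(\lambda)$. This condition defines an open neighbourhood of $\lambda$ in the product
topology. Finitely many such neighbourhoods cover the compact set
\[
\Lambda=\prod_{p\in\cP}\{\lambda_p\in\bC\colon|\lambda_p|\le\N p+2\}.
\]
Therefore one finite set $S$ and one constant $C\ge1$ serve for all $\lambda\in\Lambda$.
Finally, only the coordinates $p\in S$ enter~\eqref{eq:control}, and if
$|\lambda_p|>\N p+2$ for one of them, then
$\|T_p\phi-\lambda_p\phi\|_{L^s(X)}\ge\|\phi\|_{L^s(X)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
Let $D\subset\bH$ be an open disc, and let $U$ be its image in $\Gamma\backslash\bH$. Apply
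Theorem~\ref{t2} with $s=2$ to a Hecke sequence. The sum over $S$ tends to zero, so
\[
\sup_D\,y^{k/2}|f_k(z)|\ge\|f_k\|_{L^2(\widetilde U)}\ge\frac1C-o(1).
\]
By Lemma~\ref{lem:sub}, the sequence has regular growth.
\end{proof}

\section{Examples to Theorems~\ref{t1} and~\ref{t2}}\label{sect:examples}

\subsection{Limits of the mass}

The last inequality in the proof of Theorem~\ref{t1} is a step towards the mass
equidistribution conjecture on compact curves.

\begin{corollary}
Let $(f_k)$ be a Hecke sequence. Every weak limit $\mu$ of the measures
$y^k|f_k|^2\,y^{-2}\dd x\,\dd y$ on $\Gamma\backslash\bH$ has full support. Moreover,
$\mu(U)\ge c(U)>0$ for each non-empty open $U$, where $c(U)$ does not depend on the
sequence.
\end{corollary}

To see this, apply Theorem~\ref{t2} to a disc whose closure lies in $U$.

\subsection{Long linear combinations of eigenforms}

The definition of a Hecke sequence asks for no rate of convergence. As a result,
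Theorem~\ref{t1} applies to very large spaces of forms. Recall that $\dim S_k\simeq k$ for
large even $k$.

\begin{corollary}
Let $\omega(k)\ge1$ tend to infinity, however slowly. Then each $S_k$ is an orthogonal sum
of at most $\omega(k)$ subspaces, spanned by Hecke eigenforms, with the following property.
Any sequence of normalized forms $f_k$, each lying in one of the summands of $S_k$,
satisfies~\eqref{eq:zeros}.
\end{corollary}

\begin{proof}
Enumerate $\cP=\{p_1,p_2,\dots\}$. Let $n=n(k)$ tend to infinity so slowly that, for large
$k$, the box $\prod_{j\le n}[-\N p_j-1,\N p_j+1]$ can be partitioned into at most
$\omega(k)$ cubes of side $1/n$. Sort an orthonormal basis of eigenforms of $S_k$ according
to the cube that contains the first $n$ eigenvalues, and take the span of each class. If a
normalized form $f$ lies in the span attached to the cube with centre $(\lambda_j)$, then
$\|T_{p_j}f-\lambda_jf\|_{L^2(X)}\le1/n$ for $j\le n$. So $(f_k)$ is a Hecke sequence.
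\end{proof}

The condition $\omega(k)\to\infty$ cannot be dropped. If the number of summands is bounded,
then for even $k$ one of them has dimension $\gtrsim k$. It contains a non-zero form with a
zero of order $\gtrsim k$ at the point $\ii$, and~\eqref{eq:zeros} fails for a small disc
around that point.

\subsection{Norms of Hecke eigenfunctions}

For exact eigenfunctions, Theorem~\ref{t2} says that every $L^s$-norm can be read off, up
to a constant, from an arbitrary open set.

\begin{corollary}
Let $U\subset\Gamma\backslash\bH$ be open and non-empty, and let $\phi$ be a Hecke--Maass
eigenform or a holomorphic Hecke eigenform for $\Gamma$. Then
\[
\|\phi\|_{L^s(X)}\le C(U)\,\|\phi\|_{L^s(\widetilde U)},\qquad1\le s\le\infty,
\]
where $C(U)$ does not depend on $\phi$, on its Laplace eigenvalue, or on its weight.
\end{corollary}

For Maass forms over $\bQ$ and $s=2$, Lindenstrauss's theorem~\cite{Lin} says more. For
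$s=\infty$, the corollary shows that the sup-norm problem on a compact Shimura curve is
local. An upper bound proved on one fixed disc holds on the whole curve, and values
comparable to the maximum are attained in every fixed disc.

\begin{thebibliography}{99}

\bibitem{BBS} J.~Benatar, A.~Borichev, M.~Sodin,
The ``pits effect'' for entire functions of exponential type and the Wiener spectrum.
J. London Math. Soc. (2) {\bf 104} (2021), 1433--1451.

\bibitem{BB} V.~Blomer, F.~Brumley,
On the Ramanujan conjecture over number fields.
Ann. of Math. (2) {\bf 174} (2011), 581--605.

\bibitem{BNS} A.~Borichev, A.~Nishry, M.~Sodin,
Entire functions of exponential type represented by pseudo-random and random Taylor series.
J. Anal. Math. {\bf 133} (2017), 361--396.

\bibitem{BL} J.~Bourgain, E.~Lindenstrauss,
Entropy of quantum limits.
Comm. Math. Phys. {\bf 233} (2003), 153--171.

\bibitem{DJ} S.~Dyatlov, L.~Jin,
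Semiclassical measures on hyperbolic surfaces have full support.
Acta Math. {\bf 220} (2018), 297--339.

\bibitem{Federer} H.~Federer,
Curvature measures.
Trans. Amer. Math. Soc. {\bf 93} (1959), 418--491.

\bibitem{GJ} S.~Gelbart, H.~Jacquet,
A relation between automorphic representations of ${\rm GL}(2)$ and ${\rm GL}(3)$.
Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 11} (1978), 471--542.

\bibitem{HS} R.~Holowinsky, K.~Soundararajan,
Mass equidistribution for Hecke eigenforms.
Ann. of Math. (2) {\bf 172} (2010), 1517--1528.

\bibitem{Huang} B.~Huang,
Effective decorrelation of Hecke eigenforms.
{\tt arXiv:2201.12481}

\bibitem{JL} H.~Jacquet, R.~P.~Langlands,
Automorphic forms on ${\rm GL}(2)$.
Lecture Notes in Math. {\bf 114}, Springer, 1970.

\bibitem{Kubert} D.~Kubert,
The universal ordinary distribution.
Bull. Soc. Math. France {\bf 107} (1979), 179--202.

\bibitem{LMR} S.~Lester, K.~Matom\"aki, M.~Radziwi{\l}{\l},
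Small scale distribution of zeros and mass of modular forms.
J. Eur. Math. Soc. {\bf 20} (2018), 1595--1627.

\bibitem{Lin} E.~Lindenstrauss,
Invariant measures and arithmetic quantum unique ergodicity.
Ann. of Math. (2) {\bf 163} (2006), 165--219.

\bibitem{LZ} A.~Lubotzky, E.~Zelmanov,
Dimension expanders.
J. Algebra {\bf 319} (2008), 730--738.

\bibitem{Marshall} S.~Marshall,
Mass equidistribution for automorphic forms of cohomological type on ${\rm GL}_2$.
J. Amer. Math. Soc. {\bf 24} (2011), 1051--1103.

\bibitem{Nelson} P.~D.~Nelson,
Quadratic Hecke sums and mass equidistribution.
Int. Math. Res. Not. (2022); {\tt arXiv:2001.08704}

\bibitem{NV} S.~Nonnenmacher, A.~Voros,
Chaotic eigenfunctions in phase space.
J. Statist. Phys. {\bf 92} (1998), 431--518.

\bibitem{Rudnick} Z.~Rudnick,
On the asymptotic distribution of zeros of modular forms.
Int. Math. Res. Not. (2005), no.~34, 2059--2074.

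\bibitem{Sarnak} P.~Sarnak,
Estimates for Rankin--Selberg $L$-functions and quantum unique ergodicity.
J. Funct. Anal. {\bf 184} (2001), 419--453.

\bibitem{SZ} B.~Shiffman, S.~Zelditch,
Distribution of zeros of random and quantum chaotic sections of positive line bundles.
Comm. Math. Phys. {\bf 200} (1999), 661--683.

\bibitem{Sound} K.~Soundararajan,
Weak subconvexity for central values of $L$-functions.
Ann. of Math. (2) {\bf 172} (2010), 1469--1498.

\bibitem{Tanner} R.~M.~Tanner,
Explicit concentrators from generalized $N$-gons.
SIAM J. Algebraic Discrete Methods {\bf 5} (1984), 287--293.

\bibitem{Tao} T.~Tao,
The logarithmically averaged Chowla and Elliott conjectures for two-point correlations.
Forum Math. Pi {\bf 4} (2016), e8.

\bibitem{Voight} J.~Voight,
Quaternion algebras.
Graduate Texts in Math. {\bf 288}, Springer, 2021.

\bibitem{Watson} T.~C.~Watson,
Rankin triple products and quantum chaos.
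Ph.D. thesis, Princeton University, 2002.

\end{thebibliography}
\end{document}
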